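\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\PP}{\mathrm{P}}

\begin{document}
\title{Random Forests Are Inconsistent for a Constant Propensity Score}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Inference for effect modification needs accurate nuisance regressions, and these are commonly supplied by Breiman's random forest. It is a long-standing question whether this algorithm, with its deep trees and response-dependent splits, is consistent even in simple models. We show that it is not. Let the covariates be uniform on a cube of any fixed dimension $p\ge2$, and let the response be an independent Bernoulli variable with a small fixed mean $q$. If each node examines fewer than $p$ coordinates, the average prediction of the forest stays below $(1-c)q$ as the sample size grows, where $c>0$ does not depend on $q$. The result allows bootstrapping or subsampling, any number of trees and any fixed node size, so it covers the default tuning. It persists for all nearby distributions. As a consequence, the two-stage estimator of effect modification can be inconsistent in a completely randomized experiment, even with cross-fitting and a known outcome regression.
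\end{abstract}
\maketitle

\section{Introduction}

A covariate is an effect modifier if the benefit of a treatment changes with its value. To find such covariates in observational data one must first remove confounding. A standard way is to regress the treatment and the outcome on the covariates and work with the residuals \cite{robinson}. Zhao, Small and Ertefaie \cite{zse} apply the lasso to these residuals. They show that the selective intervals of \cite{lee} remain valid if the two regressions are accurate enough; in particular, the propensity score must be estimated with error $o_p(n^{-1/4})$. Similar conditions underlie double machine learning \cite{dml}. Recent work sharpens how nuisance errors propagate \cite{gu,hu}, but takes their size as given.

The learner recommended in \cite{zse}, and widely used elsewhere, is the random forest of Breiman \cite{breiman}. The practical value of the theory therefore rests on the accuracy of this algorithm. Indeed, in the low-dimensional simulations of \cite{zse} with forests, coverage fails in the settings where the fitted propensity score is most biased. This paper asks the most basic question about the first stage: does the forest converge to the right function at all?

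\subsection{Defining the consistency problem}

Breiman's forest has two features that make it hard to analyze. Its splits are chosen with the same responses that are later averaged, and its trees are grown until the nodes are pure or of bounded size. Existing consistency theorems remove one of these features; see \cite{tour} for a review. Some use splits that ignore the averaged responses \cite{biau,wager}. Others restrict the growth of the trees \cite{sbv,chi,klusowski}. The exception is the second theorem of Scornet, Biau and Vert \cite{sbv}, which treats fully grown trees on small subsamples. It assumes an additive model, Gaussian noise and an unverified hypothesis about the dependence between the partition and the noise. Arnould, Boyer and Scornet \cite{abs} prove consistency of interpolating median forests and give evidence that Breiman's forest may behave in the same way.

The known negative results have other causes. Biau, Devroye and Lugosi \cite{bdl} construct a distribution with infinitely many stripes that distracts a greedy tree. They and Tang, Garreau and von Luxburg \cite{tang} also describe forests that fail because they average too little. Cattaneo, Klusowski and Tian \cite{ckt} study pointwise errors near the boundary.

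The closest earlier work concerns rare responses. Wager and Athey \cite{wager} show by simulation that adaptive forests can be biased in the corners of the covariate space. Phelps, Lizotte and Woolford \cite{phelps1,phelps2} observe that prevalence estimates depend on the tuning of the forest, and they examine trees grown on very few positive cases. To our knowledge, it has not been proved that a bias survives in large samples from a fixed, smooth model.

\subsection{Causal model and the forest}\label{sec:model}

We observe independent copies $(X_i,T_i,Y_i)$, $i=1,\dots,n$, with $X_i\in[0,1]^p$ and $T_i\in\{0,1\}$. As in \cite{zse},
\begin{equation}\label{eq:model}
Y_i=\eta(X_i)+T_i\Delta(X_i)+\epsilon_i,\qquad \E[\epsilon_i\mid X_i,T_i]=0.
\end{equation}
The nuisance functions are $\mu_t(x)=\E[T\mid X=x]$ and $\mu_y(x)=\E[Y\mid X=x]$.

A tree for $\mu_t$ is grown on $a_n$ observations, drawn with or without replacement. The \emph{weight} of an observation is the number of times it is drawn. A node is a leaf if its responses are all equal or its total weight is at most $m$. At any other node, $r$ of the $p$ coordinates are drawn uniformly at random. Among these coordinates, the split that most reduces the weighted sum of squares is made, at the midpoint of two consecutive values in the node. Ties are broken by a priority order on the pairs (coordinate, rank of the threshold), either fixed or drawn independently of the data. A leaf predicts its weighted mean response.

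The forest $\hat\mu_t$ is the average of any number of such trees, finite or infinite. In the \texttt{randomForest} package \cite{liaw}, $r$ is \texttt{mtry} and $m$ is \texttt{nodesize}. The defaults use the bootstrap, with $r=\max(\lfloor p/3\rfloor,1)$ for regression and $r=\lfloor\sqrt p\rfloor$ for classification. For a binary response the Gini criterion gives the same splits as the sum of squares.

\subsection{Our result}

We show that the forest underestimates a small constant propensity score by a fixed proportion whenever $r<p$. The reason is geometric. Suppose one treated point lies among $N$ controls. It typically ends in a thin slab, formed by two splits in the same coordinate, one on each side of it. Each split gives it half of an empty gap whose expected volume is about $1/N$. If the two splits are consecutive, the point receives its fair share $1/N$.

Now suppose a split in another coordinate comes between them and keeps a fraction $\rho$ of the node. Only the fraction $\rho$ of the first half-gap stays with the treated point. The second gap is measured in the narrower node and still has expected volume about $1/N$. The point therefore receives $(1+\rho)/(2N)$. For $p=2$ and $r=1$ this happens with probability near $1/4$, and $\rho$ has mean near $1/4$. The expected share is then about $29/32$ of the fair one.

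This calculation is only an illustration. Under a fixed distribution the number of treated points grows with $n$, and every small node has been selected by a long sequence of greedy decisions. We handle this dependence with a form of sample compression \cite{littlestone}. A small fraction of the treated points divides the tree into pieces of bounded complexity. Within a piece, the splits depend on the controls only through coarse counts, which say almost nothing about the gaps.

Section~\ref{sec:splits} reviews the geometry of the splits. Section~\ref{sec:volume} bounds the volume of the treated leaves, and Section~\ref{sec:main} gives the main theorem. Section~\ref{sec:app} applies it to effect modification, and Section~\ref{sec:disc} discusses its scope. All proofs are in the Appendix.

\section{Review of splitting with a binary response}\label{sec:splits}

Assume that no two sample points share a coordinate, which holds almost surely in our models. The first part of the next lemma is the boundary-point property of Fayyad and Irani \cite{fayyad}, stated for the sum of squares.

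\begin{lemma}\label{lem:split}
\textup{(a)} Every split falls between a treated point and a control.

\textup{(b)} Suppose a split cuts off only controls, of total weight $a$. Let $w$ be the weight of the adjacent treated point, and $b$ the weight of the run of controls that follows this point in the same coordinate. Then $b\le4a+3w$.
\end{lemma}

Call the treated point in part (a) the \emph{anchor} of the split. Move every threshold onto its anchor, leaving the anchor on its original side. Each node then has an \emph{anchored box}, which contains the same sample points as its true box. Unless stated otherwise, the volume and faces of a node refer to its anchored box. The \emph{gap} of a split is the slab of the parent's anchored box lying strictly between the anchor and the adjacent control. It contains no sample point.

A split is \emph{flat} if its anchor also anchors an earlier split in the same coordinate. Equivalently, one child has zero volume. That child contains the anchor alone and is a leaf, and we say that the anchor is \emph{isolated}. A split is \emph{proper} if it is not flat and both children contain treated points.

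\begin{lemma}\label{lem:geom}
\textup{(a)} The subtree of a node with $k$ treated points has at most $2pk$ splits.

\textup{(b)} Gaps of splits in the same coordinate are disjoint.

\textup{(c)} Up to a null set, the true box of a leaf is covered by its anchored box and the gaps of the at most $2p$ splits that define its faces.
\end{lemma}

Suppose $P$ is isolated in coordinate $j$. Let $A_P$ be the node of the flat split, and $B_P$ the node of the earlier split anchored at $P$ in coordinate $j$. Define
\[
\rho_P=\frac{\text{area of the cross-section of $A_P$ orthogonal to coordinate $j$}}
{\text{area of the cross-section of $B_P$ orthogonal to coordinate $j$}}\in(0,1].
\]
Put $\rho_P=1$ if $P$ is not isolated.

\section{Volume of the treated leaves}\label{sec:volume}

We first study one tree in a Poisson model. Let $\vol$ be $K$ times Lebesgue measure on the cube.

\begin{assumption}[Poisson model]\label{as:poisson}
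The treated points and the controls form independent Poisson processes with intensities $\vol$ and $\lambda\vol$. Their weights are independent copies of a positive integer variable $w$ with $\E w^2\le4$.
\end{assumption}

We keep $p$, $r$, $m$ and $\lambda$ fixed and let $K\to\infty$. An event holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability at most $e^{-bK}$ for all large $K$. Here $b>0$ may depend on the fixed parameters, and the bound is uniform over the law of $w$.

Let $L$ be the union of the true boxes of the leaves that contain a treated point. The tree predicts zero outside $L$ and at most one inside it.

\begin{proposition}\label{prop:volume}
Under Assumption~\ref{as:poisson}, for every $\delta>0$ and all sufficiently large $\lambda$, the following holds w.o.p. All but $\delta K$ treated points are isolated, and
\[
\lambda\vol(L)\le\sum_{P\text{ treated}}\frac{1+\rho_P}{2}+\delta K.
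\]
\end{proposition}

Thus the calculation in the Introduction gives a valid upper bound, despite the greedy selection of the nodes.

\section{Inconsistency of the forest}\label{sec:main}

It remains to show that $\rho_P$ is often bounded away from one. A tree could avoid this by shaving treated points one at a time from the faces of a very large node. The next lemma rules that out.

\begin{lemma}\label{lem:proper}
Under Assumption~\ref{as:poisson}, there is $c_1=c_1(p,m)>0$ such that, for all sufficiently large $\lambda$, w.o.p.\ the tree has at least $c_1K$ proper splits.
\end{lemma}

Proper splits create many nodes with few treated points. In such nodes the random choice of coordinates produces the loss.

\begin{proposition}\label{prop:loss}
Under Assumption~\ref{as:poisson}, if $r<p$, there is $c_2=c_2(p,m)>0$ such that, for all sufficiently large $\lambda$, w.o.p.
\[
\sum_{P\text{ treated}}(1-\rho_P)\ge c_2K.
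\]
\end{proposition}

We now return to the algorithm of Section~\ref{sec:model}.

\begin{assumption}[Tuning]\label{as:tuning}
The integers $p\ge2$, $1\le r<p$ and $m\ge1$ are fixed. The resample size satisfies $a_n\le n$ and $a_n/\log n\to\infty$.
\end{assumption}

Let $\PP_q$ be the law under which $X$ is uniform on $[0,1]^p$ and $T$ is an independent Bernoulli variable with mean $q$.

\begin{theorem}\label{thm:main}
Under Assumption~\ref{as:tuning}, there are $c>0$ and $q_0>0$, depending only on $p$ and $m$, such that for every $q\in(0,q_0]$,
\begin{equation}\label{eq:main}
\PP\left(\int\hat\mu_t(x)\,dx\le(1-c)\int\mu_t(x)\,dx\right)\longrightarrow1
\end{equation}
under $\PP_q$. Moreover, there is $\kappa=\kappa(p,m,q)>0$ such that \eqref{eq:main} holds for every law of $(X,T)$ whose density with respect to $\PP_q$ lies between $(1+\kappa)^{-1}$ and $1+\kappa$. For all these laws, $\|\hat\mu_t-\mu_t\|_2$ is bounded away from zero with probability tending to one.
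\end{theorem}

The second statement includes dependent covariates and smooth nonconstant propensity scores. The bias is present in each tree, so neither more trees nor smaller subsamples remove it. Since the proof bounds the volume of $L$, it also applies to the vote fractions of a classification forest.

\section{Application: effect modification in a randomized experiment}\label{sec:app}

For a submodel $\mathcal M\subseteq\{1,\dots,p\}$, the estimator $\hat\beta_{\mathcal M}$ of \cite{zse} is the least squares fit of $Y_i-\hat\mu_y(X_i)$ on $\{T_i-\hat\mu_t(X_i)\}(1,X_{i,\mathcal M})$. We use cross-fitting with two equal folds, and write $\hat\beta_{\mathcal M,1}$ for the coefficient of the first covariate.

\begin{corollary}\label{cor:effect}
Let $(X,T)$ have law $\PP_q$ with $q\le q_0$, and let $\hat\mu_t$ be a forest satisfying Assumption~\ref{as:tuning}.

\textup{(a)} In \eqref{eq:model}, let $\eta$ be bounded, $\E\epsilon^2<\infty$ and $\Delta(x)=\beta(x_1-1/2)$ with $\beta>0$. Let $\hat\mu_y$ be any $L^2$-consistent estimator, or $\mu_y$ itself. Then for some $\gamma>0$,
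\[
\PP\bigl(\hat\beta_{\mathcal M,1}\le(1-\gamma)\beta\text{ for every }\mathcal M\ni1\bigr)\longrightarrow1.
\]

\textup{(b)} Let $Y$ be Bernoulli with mean $q$ and independent of $(X,T)$. Let $\hat\mu_y$ be an independently randomized forest with the same tuning. Then, although the treatment has no effect,
\[
\liminf_{n\to\infty}\E\bigl[\{T_i-\hat\mu_t(X_i)\}\{Y_i-\hat\mu_y(X_i)\}\bigr]\ge c^2q^2.
\]
\end{corollary}

In part (a) the effect is exactly linear, so the target of \cite{zse} equals $\beta$ in every submodel containing the first covariate. Hence any interval that shrinks to the estimate covers the target with probability tending to zero, however the submodel was selected. Part (b) shows that the estimating equation can also be biased when both regressions are forests. The theorems of \cite{zse} are not contradicted: their assumption on the accuracy of the treatment model fails.

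\section{Discussion}\label{sec:disc}

\subsection{When is a forest a good nuisance estimator?}

Our example has no confounding, a constant regression function and bounded noise independent of the covariates. The failure comes from using the same responses to place the last splits and to label the leaves. Honest trees \cite{wager} avoid this, and so do trees with suitably restricted growth \cite{sbv,klusowski}. Theorem~\ref{thm:main} shows that such restrictions cannot simply be dropped. In particular, consistency of fully grown, subsampled forests fails for additive models with bounded, skewed noise.

\subsection{Assumptions in the paper}

The constants $c$ and $q_0$ produced by the proof are very small, and we do not determine the size of the bias. Nor do we claim that this mechanism explains the simulations in \cite{zse}, whose low-dimensional design has $r=p$.

The condition $r<p$ enters only through Proposition~\ref{prop:loss}. The parameter $m$ limits the size of a node that may be split. Algorithms that instead impose a minimum size on both children are not covered. The theorem concerns estimated probabilities and does not imply that the majority-vote classifier is inconsistent.

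\subsection{Future directions}

Two cases remain open. When $r=p$, the loss described here should vanish to first order in $q$, but a smaller bias may remain. With a constant regression function and symmetric noise, reflection of the responses shows that the forest is unbiased. Our argument therefore does not decide consistency under Gaussian noise.

\appendix
\section{Proofs}

Throughout, $C$ denotes a constant depending only on $p$ and $m$. In the Poisson model we work on the event that there are between $0.9K$ and $2K$ treated points, which holds w.o.p.

\subsection{Proof of Lemmas~\ref{lem:split} and~\ref{lem:geom}}

Consider a node with total weight $\Omega$ and treated weight $\pi\Omega$, where $0<\pi<1$. A split with weight $u$ and treated weight $t$ on one side reduces the sum of squares by
\[
\frac{t^2}{u}+\frac{(\pi\Omega-t)^2}{\Omega-u}-\pi^2\Omega=\frac{\Omega(t-\pi u)^2}{u(\Omega-u)}.
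\]
Give the trivial splits $u=0$ and $u=\Omega$ the value zero. Along a run of controls, $t$ is fixed and the left side is strictly convex in $u$. A split inside the run is therefore strictly worse than one end of the run. That end has positive value, so it is not trivial. Exchanging the labels handles runs of treated points and proves Lemma~\ref{lem:split}(a).

For part (b), the chosen split has $u=a$ and $t=0$. Its optimality gives, for every split in the same coordinate with $u\ge a$,
\[
|t-\pi u|\le\pi\sqrt{au}\le\pi(a+u)/2.
\]
This also holds at $u=\Omega$. Taking $u=a+w$ gives $w\le2\pi(a+w)$. Taking $u=a+w+b$ gives $\pi(w+b)\le2w$. Hence $w+b\le4(a+w)$.

For Lemma~\ref{lem:geom}(a), a point anchors at most two splits in each coordinate. For (b), nodes that are not nested have disjoint anchored boxes. If they are nested, the later gap lies between two sample points of one child, so it misses the earlier gap.

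For (c), let $x$ lie in the true box of a leaf but not in its anchored box, and on no hyperplane through an anchor. Consider the first split on the path to the leaf at which $x$ leaves the anchored box. Then $x$ lies between the anchor and the true threshold, hence in the gap. It also lies beyond all sample points of the child in that direction. A later split moving the same face would discard $x$, so this split defines a face of the leaf. \qed

\subsection{Skeletons and a union bound}

A \emph{skeleton} on a finite set $F$ is a binary tree of boxes, starting from the cube. Each cut is an axis-parallel hyperplane through a point of $F$ in the current box, and that point is assigned to a specified side. The anchored boxes of the tree form a skeleton on the treated points.

Given $F$, a skeleton is determined by its \emph{code}: its shape, the coordinate and side of each cut, and the number of points of $F$ in each terminal box. There are at most
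\begin{equation}\label{eq:codes}
4^s(2p)^s2^{s+|F|}
\end{equation}
codes with $s$ cuts. A \emph{marked} skeleton also carries three binary marks at each node.

\begin{lemma}\label{lem:thin}
Any $s$ nodes of the tree appear, with the same anchored boxes, in a skeleton with at most $5ps$ cuts anchored at treated points. If both children of a node are among them, its split is one of these cuts.
\end{lemma}

\begin{proof}
The union of the paths from the root to the chosen nodes has fewer than $s$ branching nodes. Keep their splits. The other splits on these paths form at most $2s$ segments, each ending at a chosen or branching node. In each segment keep only the last split that moves each of the $2p$ faces, in the original order. This leaves the final box of the segment unchanged. The intermediate boxes can only grow, so each retained anchor lies in the box that it cuts.
\end{proof}

We say that a skeleton $S$ with anchor set $F$ is \emph{frozen} when $F$ and $S$ are deterministic and the treated points consist of $F$ together with a Poisson process of intensity $\vol$. Controls, weights and the random draws of the tree have their usual laws. Treated points outside $F$ are called \emph{free}.

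\begin{lemma}\label{lem:union}
There is an increasing function $h$, depending only on $p$, with $h(\varepsilon)\to0$ as $\varepsilon\to0$ and the following property. Attach an event to each marked skeleton with at most $\varepsilon K$ cuts. Suppose that it has probability at most $e^{-bK}$ when the skeleton is frozen, where $b>h(\varepsilon)$. Then w.o.p.\ the event occurs for no such skeleton anchored at the actual treated points.
\end{lemma}

\begin{proof}
For a Poisson process $\Pi$ of intensity $\vol$ and $f\ge0$, the multivariate Mecke equation \cite[Theorem 4.4]{last} states that
\[
\E\sum_{F\subset\Pi,\ |F|=k}f(F,\Pi\setminus F)=\frac1{k!}\int\E f(F,\Pi)\,d\!\vol^{\otimes k}(F).
\]
By \eqref{eq:codes}, the expected number of skeletons whose event occurs is at most
\[
e^{-bK}C^{\varepsilon K}\sum_{k\le\varepsilon K}K^k/k!.
\]
The sum is at most $(e/\varepsilon)^{\varepsilon K}$ if $\varepsilon\le1$, and at most $e^K$ in general. Take $h(\varepsilon)=C\varepsilon\log(2+1/\varepsilon)$.
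\end{proof}

\begin{lemma}\label{lem:rough}
There is an increasing function $g$, depending only on $p$ and $m$, with $g(\varepsilon)\to0$ as $\varepsilon\to0$, such that for every $\varepsilon>0$ the following hold w.o.p.

\textup{(a)} Take at most $\varepsilon K$ splits and at most $\varepsilon K$ leaves containing treated points. The union of the gaps of these splits and the anchored boxes of these leaves has volume at most $g(\varepsilon)K/\lambda$.

\textup{(b)} Any collection of at most $\varepsilon K$ nodes with total volume at most $\varepsilon K$ contains at most $g(\varepsilon)K$ treated points.

\textup{(c)} Any $\varepsilon K$ leaves containing treated points have true boxes of total volume at most $g(2p\varepsilon)K/\lambda$.

\textup{(d)} The volumes of all gaps sum to at most $CK/\lambda$.
\end{lemma}

\begin{proof}
For (a), Lemma~\ref{lem:thin} represents the splits and leaves by a marked skeleton with at most $15p\varepsilon K$ cuts. Freeze it. At each marked cut, sweep the parent box from the hyperplane toward the side not containing the anchor, until a control is met or the box ends. Sweep each marked leaf until $m+1$ controls are met or the box ends. For the true skeleton, these sweeps cover the set in (a).

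Perform the sweeps in turn. The controls in the unswept region remain Poisson, so the total new volume swept is stochastically bounded by a sum of at most $(m+2)\varepsilon K$ independent exponentials of rate $\lambda$. It exceeds $tK/\lambda$ with probability at most $2^{(m+2)\varepsilon K}e^{-tK/2}$. Apply Lemma~\ref{lem:union} with $t=2h(15p\varepsilon)+2(m+2)\varepsilon$.

For (b), freeze a skeleton representing the nodes. It has at most $5p\varepsilon K$ anchors. The number of free points in the marked boxes is Poisson with mean at most $\varepsilon K$, and exceeds $tK$ with probability at most $e^{(2\varepsilon-t)K}$. Apply Lemma~\ref{lem:union} with $t=h(5p\varepsilon)+3\varepsilon$.

Part (c) follows from (a) and Lemma~\ref{lem:geom}(c). Part (d) follows from (a) with $\varepsilon=4p$ and Lemma~\ref{lem:geom}(a,b).
\end{proof}

\subsection{Division of the tree into pieces}\label{sec:pieces}

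Fix an integer $W\ge2$. A node with $k$ treated points has \emph{level} $\lfloor k/W\rfloor$. A node of positive level has at most one child of the same level. Such nodes therefore form maximal paths of constant level, which we call \emph{chains}. Each chain has a \emph{top} and a \emph{bottom}. The children of a bottom of level $\ell$ have levels below $\ell$ with sum at most $\ell$. By induction, a root of level $\ell$ gives at most $2\ell-1$ chains. There are thus at most $4K/W$ chains.

The cube is partitioned into at most $12K/W$ \emph{pieces} of three kinds:
\begin{itemize}
\item a \emph{shell}, which is the top of a chain with its bottom, called the \emph{hole}, removed;
\item a child of a bottom that has level zero;
\item a bottom that is a leaf, which we call \emph{crowded}.
\end{itemize}
A piece that is not crowded has fewer than $W$ treated points. There are at most $2K/W$ crowded pieces. For large $\lambda$, Lemma~\ref{lem:rough}(a) bounds their volume by $2K/W$, so they contain at most $g(2/W)K$ treated points.

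Apply Lemma~\ref{lem:thin} to the bottoms and their children. Mark the tops, the bottoms and the pieces of level zero. The resulting \emph{coarse skeleton} has at most $60pK/W$ cuts. It determines the pieces and the splits at the bottoms. When we take union bounds below, we consider only marked skeletons of this form. Almost surely, no free point lies on a hyperplane of the skeleton.

\subsection{Proof of Proposition~\ref{prop:volume}}

Let $\delta<1/2$. It suffices to prove the result with $C\delta$ in place of $\delta$. We choose $W$ large, then a constant $\zeta>0$ small, and finally $\lambda$ large.

\emph{Step 1: most pieces are regular.}
Cut each piece by all axis-parallel hyperplanes through its treated points and along the faces of its hole, if it has one. Call the resulting boxes \emph{cells}. A piece with fewer than $W$ treated points has at most $J=(W+2)^p$ cells. Call such a piece \emph{regular} if
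\begin{itemize}
\item[(R1)] every cell with a free point as a vertex has volume at least $\zeta$;
\item[(R2)] every union of cells of volume $V\ge\zeta$ contains at least $(1-\delta)\lambda V$ controls.
\end{itemize}
Call it \emph{irregular} otherwise.

Freeze a coarse skeleton. A uniform point inserted into a cell of volume $v$ divides it into $2^p$ boxes. The smallest has volume $v\prod_j\min(U_j,1-U_j)$, with independent uniform $U_j$. The product has a finite moment of order $-1/2$. Hence the locations that create a box smaller than $\zeta$ have volume at most $C\sqrt{\zeta v}$. By the Mecke equation, a piece of volume $V$ has fewer than $W$ treated points and violates (R1) with probability at most
\[
CJ\sqrt{\zeta V}\;\PP\{\mathrm{Poisson}(V)<W\}.
\]
This tends to zero with $\zeta$, uniformly in $V$. By Chebyshev's inequality, the corresponding probability for (R2) is at most $2^J/(\delta^2\lambda\zeta)$.

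Thus each piece is irregular with probability at most $\tau$, where $\tau$ can be made arbitrarily small. The pieces are disjoint, so these events are independent. More than $K/W^2$ of them occur with probability at most $2^{12K/W}\tau^{K/W^2}$. For small $\tau$, Lemma~\ref{lem:union} shows that w.o.p.\ the irregular pieces of the true tree contain at most $K/W$ treated points.

Let $P$ be a free point in a regular piece. If its leaf had positive volume, the leaf would contain a cell with vertex $P$. It would then contain more than $m$ controls for large $\lambda$, which is impossible. So $P$ is isolated.

\emph{Step 2: the splits depend only on cell counts.}
For a frozen coarse skeleton $S$, let $\mathcal G$ be generated by the treated points and their weights, the random draws of the tree, and the list of control weights in each cell. Given $\mathcal G$, the controls are independent and uniform in their cells.

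There is a $\mathcal G$-measurable construction that returns the true anchored tree whenever $S$ is its coarse skeleton. Proceed from the root, describing candidate splits by anchor, coordinate and side.
\begin{itemize}
\item At a bottom, read the split from $S$.
\item At a node contained in a piece, every candidate follows cell boundaries. Its criterion and priority are known, as is the stopping rule.
\item At a chain node above the bottom, choose the best candidate among those that leave the hole inside one child. Each of these passes through a treated point of the shell or along a face of the hole, so its criterion and priority are known. The true split belongs to this set and is best overall. It is therefore the one chosen.
\end{itemize}
In the next step the tree means this reconstructed tree. If the construction fails, we take the event considered there to be empty.

\emph{Step 3: the gaps are not inflated.}
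Let $P$ be a free point in a regular piece, isolated in coordinate $j$. Since $P$ lies on no coarse hyperplane, both $A_P$ and $B_P$ lie inside its piece or on the chain of its shell. For each of their two splits, define the \emph{layer} as the part of the node between the hyperplane through $P$ and the next cell boundary in coordinate $j$, on the side of the gap.

The layer avoids the hole, because the split does not cut the hole and the faces of the hole are cell boundaries. It is a union of cells, one of which has $P$ as a vertex. It therefore has volume $V\ge\zeta$ and contains $N\ge(1-\delta)\lambda V$ controls. Given $\mathcal G$, the volume of the gap is $V$ times the minimum of $N$ independent uniforms. This is stochastically bounded by an exponential of rate $(1-\delta)\lambda$.

Each $P$ has one gap above it and one below it. The upper gaps are conditionally independent. Indeed, those in the same coordinate have disjoint layers, and those in different coordinates depend on different coordinates of the controls. The same holds for the lower gaps. Let $G_P$ and $G'_P$ be the gaps at $A_P$ and $B_P$, and put
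\[
M_P=\tfrac12\{\vol(G_P)+\rho_P\vol(G'_P)\}.
\]
The ratios $\rho_P$ are $\mathcal G$-measurable. Apply Bernstein's inequality separately to the upper and lower gaps, each family having at most $2K$ members. Except with conditional probability $2e^{-\delta^2K/6}$,
\begin{equation}\label{eq:gaps}
(1-\delta)\lambda\sum_PM_P\le\sum_P\frac{1+\rho_P}2+\delta K,
\end{equation}
where the sums run over the free points of regular pieces. Choose $W$ with $h(60p/W)<\delta^2/7$. By Lemma~\ref{lem:union}, \eqref{eq:gaps} holds w.o.p.\ for the true tree.

\emph{Step 4: from anchored boxes to true boxes.}
The number $M_P$ is the true thickness of the leaf of $P$ times its anchored cross-section. Each remaining true face differs from the anchored face by half the thickness of a gap. Call $P$ \emph{distorted} if one of these gaps is thicker than $\delta$ times the corresponding anchored side of the leaf. If $P$ is not distorted, its true leaf has volume at most $(1+\delta)^{p-1}M_P$.

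Fix a split with gap $G$, and consider the points it distorts on one side of its hyperplane. For each such $P$, the layer at $A_P$ has the same cross-section as the leaf, so it touches this hyperplane. Its area of contact times the thickness of $G$ gives a volume of at least $\delta\zeta$. Layers in different pieces are disjoint, so almost every point of the hyperplane is touched by at most $W$ layers from that side. The split therefore distorts at most $2W\vol(G)/(\delta\zeta)$ points in all. By Lemma~\ref{lem:rough}(d), at most $CWK/(\lambda\delta\zeta)\le K/W$ points are distorted when $\lambda$ is large.

Finally, call a treated point exceptional if it is a coarse anchor, lies in a crowded or irregular piece, or is distorted. There are at most $\varepsilon_WK$ such points, where
\[
\varepsilon_W=(60p+2)/W+g(2/W).
\]
Take $W$ large enough that $\varepsilon_W\le\delta$ and $g(2p\varepsilon_W)\le\delta$. All other points are isolated. By Lemma~\ref{lem:rough}(c), the true leaves of the exceptional points have volume at most $\delta K/\lambda$. Combining this with \eqref{eq:gaps} proves the proposition. \qed

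\subsection{Proof of Lemma~\ref{lem:proper}}

We use the pieces of Section~\ref{sec:pieces} with a new value of $W$. We choose $W$ large, then $V_0\ge100W$ large, then $c_1$ small, and finally $\lambda$ large. Call a shell \emph{bare} if
\begin{itemize}
\item[(i)] its volume is at most $100W$ and it contains at most $6000p$ coarse anchors;
\item[(ii)] its hole has volume at least $V_0$;
\item[(iii)] it contains at least $W/100$ free points;
\item[(iv)] no split on its chain above the bottom is proper.
\end{itemize}

\emph{Step 1: few proper splits imply many bare shells.}
Suppose there are fewer than $c_1K$ proper splits. Consider disjoint nodes that have positive volume and contain treated points. The last common ancestor of any two has a proper split. Any such family therefore has at most $c_1K+1\le2c_1K$ members.

We count the treated points outside bare shells. Crowded pieces contain at most $g(2/W)K$. Pieces of level zero contain at most $2Wc_1K+12K/W$, since a node of zero volume holds one point. At most $K/(50W)$ shells violate (i), by the bounds on total volume and on the number of anchors. They contain at most $0.02K$ points. Shells violating (iii) contain at most $0.04K+60pK/W$ points, and those violating (iv) at most $Wc_1K$.

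If a shell satisfies (i) but not (ii), its top has volume at most $2V_0$. The maximal such tops are disjoint, so there are at most $2c_1K$ of them. By Lemma~\ref{lem:rough}(b), they contain at most $g(4V_0c_1)K$ points.

For large $W$ and small $c_1$, at least $K/2$ treated points remain. Hence there are at least $K/(2W)$ bare shells.

\emph{Step 2: a bare shell has unusually even spacings.}
A shell consists of $2p$ \emph{prisms}, one over each face of the hole, and a corner region. The corner region is outside the range of the hole in at least two coordinates. Under (i) and (ii), its volume is at most $p^2(100W)^2/V_0$. Also, each cross-section of the top is at most twice the corresponding cross-section of the hole.

Suppose a bare shell has no free point in its corner region. Then some prism contains $s\ge W/(200p)$ free points $P_1,\dots,P_s$. Let $j$ be its normal coordinate, and let $t_1<\dots<t_s$ be their positions in this coordinate, measured from the outer face inward.

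By (iv), every split along the chain is flat or discards only controls. So $P_l$ leaves the chain through a flat split. This split is in coordinate $j$, since any other hyperplane through $P_l$ would cut the hole. It is preceded by a split at $t_l$ that discards only controls. At that time $P_{l-1}$ has already been removed by a flat split at $t_{l-1}$.

Let $a_l$ be the control weight in the top between $t_{l-1}$ and $t_l$. Let $b_l$ be the control weight in the prism between $t_l$ and $t_{l+1}$, and $w_l$ the weight of $P_l$. The discarded weight is at most $a_l$. The run following $P_l$ has weight at least $b_l$, unless a coarse anchor of the shell has its position in $(t_l,t_{l+1})$. Lemma~\ref{lem:split}(b) gives
\begin{equation}\label{eq:even}
b_l\le4a_l+3w_l
\end{equation}
for all but $6000p$ of the indices $2\le l\le s-1$.

\emph{Step 3: such spacings are unlikely.}
Freeze the coarse skeleton and fix a shell satisfying (i) and (ii). On the event that it has fewer than $W$ treated points, consider the following failures, for a constant $\zeta'>0$:
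\begin{itemize}
\item a free point lies in the corner region;
\item two free points of a prism bound a section of it with volume below $\zeta'$;
\item some $a_l$ or $b_l$ differs by more than ten percent from its mean given the treated points, or some $w_l$ exceeds $\lambda\zeta'/15$.
\end{itemize}
The first has probability at most $p^2(100W)^2/V_0$, and the second at most $CW\zeta'$. When the second does not occur, the third has probability at most $CW/(\lambda\zeta')$, by the inequalities of Chebyshev and Markov. Choosing $V_0$, $\zeta'$ and $\lambda$ in turn makes the total at most $e^{-W}$, uniformly over the shell.

In the absence of these failures, \eqref{eq:even} implies
\[
t_{l+1}-t_l\le10(t_l-t_{l-1}).
\]
Given $s$, the spacings are normalized independent exponentials. For even $l$, these inequalities are therefore independent events of probability $10/11$. All but $6000p$ of them hold with probability at most
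\[
(s+1)^{6000p}(10/11)^{(s-2)/2-6000p}.
\]
Sum over the $2p$ prisms, using $W/(200p)\le s<W$. For large $W$, bareness implies an event of probability at most $e^{-bW}$, where $b=b(p)>0$. This event depends only on the points in the shell.

These events are independent across shells. At least $K/(2W)$ of them occur with probability at most $2^{4K/W}e^{-bK/2}$. Take $W$ so large that $b/2>4/W+h(60p/W)$. By Lemma~\ref{lem:union}, w.o.p.\ there are fewer than $K/(2W)$ bare shells. Together with Step 1, this proves the lemma. \qed

\subsection{Proof of Proposition~\ref{prop:loss}}

Let $k_0=\lceil4/c_1\rceil$. Call a node \emph{small} if it is created by a split that is not flat and contains between $1$ and $k_0$ treated points.

The proper splits form a binary tree under ancestry. By Lemma~\ref{lem:proper}, its terminal children are at least $c_1K$ disjoint nodes containing treated points. At most $2K/k_0\le c_1K/2$ of them have more than $k_0$ treated points, and the others are small. Hence there are at least $c_1K/(2k_0)$ maximal small nodes.

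Call a maximal small node \emph{alternating} if no split in its subtree uses the same coordinate as the split just above it. Condition on the data and on the tree grown down to the maximal small nodes. Their subtrees use independent draws, and each has at most $2pk_0$ splits. Since $r<p$, a draw omits any given coordinate with probability at least $1/p$. Each node is therefore alternating with probability at least $p^{-2pk_0}$. So w.o.p.\ at least $c_3K$ are alternating, where $c_3=c_1p^{-2pk_0}/(4k_0)$.

For $\xi\in(0,1/2)$, call a small node \emph{fat} if it has more than the fraction $1-\xi$ of its parent's volume. We claim that, for some $\xi=\xi(p,m)$, w.o.p.\ at most $c_3K/4$ nodes are fat.

Condition on the number $k\le2K$ of treated points. Fix a code with at most $4pK$ cuts, and apply it to these $k$ independent uniform points. At each cut reveal its anchor, its position and the points on each side. Since the code prescribes ranks, the unrevealed coordinates remain independent and uniform in their current intervals.

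At a cut that is not flat, a child with at most $k_0$ points has relative length equal to a uniform order statistic of rank at most $k_0+1$. This exceeds $1-\xi$ with conditional probability at most $(k_0+1)\xi$. The code thus produces more than $c_3K/4$ fat nodes with probability at most
\[
2^{4pK}\{2(k_0+1)\xi\}^{c_3K/4}.
\]
By \eqref{eq:codes} there are at most $e^{CK}$ codes. Taking $\xi$ small proves the claim.

By Proposition~\ref{prop:volume}, for large $\lambda$ at most $c_3K/4$ treated points are not isolated. Discard the alternating nodes whose subtrees contain such a point or a fat node. At least $c_3K/2$ remain.

In each remaining node, follow a treated point down to the first flat split. Let $A$ be the node of that split, $P$ its anchor and $j$ its coordinate. The node $A$ is small, and the split that created it uses a coordinate other than $j$. The earlier split anchored at $P$ in coordinate $j$ therefore lies above the parent of $A$. Since $A$ is not fat, $\rho_P\le1-\xi$. These points $P$ are distinct, so the proposition holds with $c_2=c_3\xi/2$. \qed

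\subsection{Proof of Theorem~\ref{thm:main}}

Put $\lambda=(1-q)/q$ and $\delta=c_2/8$. In the Poisson model there are w.o.p.\ at most $(1+\delta)K$ treated points. For small $q$, Propositions~\ref{prop:volume} and~\ref{prop:loss} give $\lambda\vol(L)\le(1-c_2/4)K$ w.o.p. Let $I$ be the Lebesgue integral of the prediction of one tree. After decreasing $q_0$,
\begin{equation}\label{eq:tree}
I\le\frac{\vol(L)}K\le\Bigl(1-\frac{c_2}4\Bigr)\frac q{1-q}\le\Bigl(1-\frac{c_2}5\Bigr)q.
\end{equation}

A subsample drawn without replacement is a Poisson sample of mean size $a_n$, with unit weights, conditioned to have size $a_n$. For sampling with replacement, take a Poisson sample of mean size $n$ and give its points independent Poisson weights with mean $\theta=a_n/n\le1$. Conditioning on size $n$ and total weight $a_n$ gives the resample. Before conditioning, the points of positive weight satisfy Assumption~\ref{as:poisson}, with
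\[
K=qn(1-e^{-\theta})\ge qa_n/2,\qquad \E w^2=\frac{\theta(1+\theta)}{1-e^{-\theta}}\le4.
\]
In both cases the conditioning event has probability at least $1/(Cn)$. Since $a_n/\log n\to\infty$, the bound \eqref{eq:tree} fails under $\PP_q$ with probability at most $e^{-ba_n}$ for large $n$, where $b=b(p,m,q)>0$.

Given the resampled indices, a tree depends on at most $a_n$ observations. Under a law with density at most $1+\kappa$ relative to $\PP_q$, the failure probability is thus at most $(1+\kappa)^{a_n}e^{-ba_n}$. This tends to zero for small $\kappa$. Since $0\le I\le1$, Jensen's inequality gives
\[
\E\Bigl(\int\hat\mu_t\,dx-(1-c_2/5)q\Bigr)_+\le\E\bigl(I-(1-c_2/5)q\bigr)_+\longrightarrow0
\]
for any number of trees. Finally, $\mu_t(x)\ge q/(1+\kappa)^2$. For small $\kappa$, Markov's inequality proves \eqref{eq:main} with $c=c_2/8$. The statement about the $L^2$ error follows from the Cauchy--Schwarz inequality. \qed

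\subsection{Proof of Corollary~\ref{cor:effect}}

Write $e=q-\hat\mu_t$ for the error of the forest trained on a given fold, and put $v=q(1-q)$.

For (a), fix $\mathcal M\ni1$. Let $Z$ consist of the constant $1$ and the variables $\sqrt{12}(X_j-1/2)$, $j\in\mathcal M$. Then $\E ZZ^{\top}=\mathrm I$, and $\Delta(X)=Z^{\top}b$, where the only nonzero entry of $b$ is $b_1=\beta/\sqrt{12}$. Note that $Y-\mu_y(X)=(T-q)\Delta(X)+\epsilon$. Apply the law of large numbers on each fold, conditionally on the other. The least squares coefficients in the basis $Z$ satisfy
\[
\hat b=v(v\mathrm I+H_n)^{-1}b+o_p(1),
\]
where $H_n$ is the average over the two folds of $\int e^2ZZ^{\top}dx$.

With probability tending to one, $\int e\,dx\ge cq$. Since $e\le q$, the set $\{e\ge cq/2\}$ then has measure at least $c/2$. The measure of $\{|u^{\top}Z|\le t\}$ tends to zero with $t$, uniformly over unit vectors $u$. Hence $H_n\succeq c'\mathrm I$ for a constant $c'>0$, and
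\[
\hat b_1/b_1\le v/(v+c')+o_p(1).
\]
There are finitely many submodels, so part (a) follows.

For (b), let $e'=q-\hat\mu_y$, and let $\mathcal X$ denote the covariates of the training fold. Given $\mathcal X$, the functions $e$ and $e'$ are independent and identically distributed. The expectation in (b) therefore equals
\[
\E\int ee'\,dx=\E\int\bigl(\E[e(x)\mid\mathcal X]\bigr)^2dx\ge\Bigl(\E\int e\,dx\Bigr)^2.
\]
By Theorem~\ref{thm:main} and boundedness, $\liminf\E\int e\,dx\ge cq$. \qed

\end{document}
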